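\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title[Positive curvature and $L^2$ harmonic forms]{Construction of positively curved metrics with $L^2$ harmonic forms outside the middle degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete open manifold of positive sectional curvature is diffeomorphic to Euclidean space. If its curvature operator is nonnegative, it has no nonzero $L^2$ harmonic forms.

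We show that positive sectional curvature alone gives neither vanishing outside the middle degree nor finiteness. For every $n\geq 11$ and every $5\leq q\leq n-5$, we construct a complete metric of bounded positive sectional curvature on $\R^n$ whose space of $L^2$ harmonic $q$-forms is infinite-dimensional. In particular, its space of bounded harmonic $q$-forms is infinite-dimensional.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $(M,g)$ be a complete noncompact Riemannian manifold of dimension $n$, and let $\cH^q(M,g)$ be its space of square integrable harmonic $q$-forms. This space reflects both the topology of $M$ and its geometry at infinity. By a theorem of Lott \cite{Lott97}, only the latter decides whether it is finite-dimensional. A basic problem is to find the geometries for which it vanishes or has finite dimension; see \cite[Section 1]{Carron}.

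The Bochner technique gives the first answers. If the Ricci curvature is nonnegative, then $\cH^q=0$ for $q=0,1,n-1,n$. If the curvature operator is nonnegative, then $\cH^q=0$ for all $q$. We refer to Yau \cite{Yau}, Greene and Wu \cite{GW}, and Dodziuk \cite{Dod81}. For nonnegative curvature operator, Li \cite{Li} also proves that the harmonic forms of a given polynomial growth form a finite-dimensional space (see also Chen and Sung \cite{CS}). This is the counterpart for forms of the theorem of Colding and Minicozzi \cite{CM} on harmonic functions.

Between these two hypotheses lies nonnegative sectional curvature. Here the Weitzenb\"ock term has no sign in general, but the topology is under good control. The Betti numbers are bounded in terms of $n$ by Gromov \cite{Gromov}. If the curvature is positive, then $M$ is diffeomorphic to $\R^n$ by Gromoll and Meyer \cite{GM}.

For harmonic forms, the corresponding results need further assumptions. Dodziuk \cite{Dod79} shows that a complete rotationally symmetric metric on $\R^n$ has $\cH^q=0$ for $q\neq 0,n/2,n$, whatever its curvature. Escobar and Freire \cite{EF}, and later Rigoli and Setti \cite{RS}, exclude $L^2$ eigenforms on nonnegatively curved manifolds with a pole, under conditions on the degree and on the decay of the curvature. In negative curvature, on the other hand, Anderson \cite{Anderson} uses warped products to show that a simply connected manifold can have $L^2$ harmonic forms outside the middle degree, disproving the Dodziuk--Singer conjecture.

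This leaves two questions for complete metrics of positive sectional curvature on $\R^n$. Does $\cH^q$ vanish for $q\neq n/2$? If not, is it at least finite-dimensional? We answer both questions in the negative.

\subsection{Statement of results}
Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq 11$ and $5\leq q\leq n-5$. Then $\R^n$ carries a smooth complete Riemannian metric $g$, whose sectional curvature is positive and bounded, such that
\[
\dim\cH^q(\R^n,g)=\infty .
\]
\end{theorem}

The dimension may be odd, and the degree may be very far from $n/2$: the degree $q=5$ occurs in every dimension $n\geq 11$. Thus the vanishing theorems above do not follow from the sign of the sectional curvature, even on a contractible manifold. Nor does Gromov's bound have an analogue for $L^2$ cohomology.

Since the metrics have bounded geometry, Li's finiteness theorem also fails under positive sectional curvature, already for bounded forms.

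\begin{corollary}\label{bounded forms}
For the metrics of Theorem \ref{main}, the space of bounded harmonic $q$-forms is infinite-dimensional.
\end{corollary}

The construction rests on the deformation of Cheeger \cite{Cheeger}, in which one multiplies a manifold by a group acting on it and then divides by the diagonal action. We apply it to the action of $\Sp(1)$ on the unit sphere of $\mathbb{H}^2\oplus\R^l$, and let the sizes of the sphere and of the group vary over a planar domain. The manifold of Theorem \ref{main} is a strictly convex hypersurface in the product of the resulting space with a Euclidean space.

Collapsing the fibres of a Hopf fibration creates small eigenvalues of the Hodge Laplacian, as observed by Colbois and Courtois \cite{CC}; see Lott \cite{Lott04} for collapse under a lower curvature bound. We exploit a difference between two exponents. When the $\Sp(1)$-orbits are shrunk to size $\delta$, the sphere carries a nontrivial $3$-form $\gamma$ with $\|d\gamma\|^2/\|\gamma\|^2=O(\delta^3)$, while its sectional curvature stays above a multiple of $\delta^2$. This leaves room to let the sizes oscillate without creating negative curvature. Each oscillation produces a class in reduced $L^2$ cohomology.

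Some cases remain open. Theorem \ref{main} does not cover the degrees $2,3,4$, their duals, or the pair $(n,q)=(10,5)$. In low degrees we only give the middle-degree forms on $\R^4$ and $\R^8$ of Example \ref{low}. We also do not know whether one metric can serve all the degrees $5\leq q\leq n-5$ at once.

\subsection{Organization of the article}
In Section \ref{section deformation} we introduce the warped Cheeger deformation, and give in Proposition \ref{criterion} a criterion for it to be nonnegatively curved. In Section \ref{section metric} we choose the warping functions and construct the positively curved metric (Proposition \ref{positive}). Section \ref{section asymptotic} describes this metric in a sequence of regions going to infinity. In Section \ref{section forms} we construct two dual families of closed $L^2$ forms, and prove Theorem \ref{main} and Corollary \ref{bounded forms}.

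\section{Warped Cheeger deformations}\label{section deformation}

\subsection{The quotient metric}
Fix an integer $l\geq 0$. Let $V=\mathbb{H}^2\oplus\R^l$, let $\rho$ be the Euclidean norm on $V$, and let $(S,g_S)$ be the unit sphere of $V$. The group $G=\Sp(1)$ acts on $V$ by left multiplication on $\mathbb{H}^2$. We give $G$ its round metric $g_G$ of curvature $1$, and denote its Lie algebra by $\mathfrak g$.

Let $\sigma:S\to[0,1]$ be the norm of the $\mathbb{H}^2$-component. The Killing field $\zeta^*$ on $S$ generated by $\zeta\in\mathfrak g$ has length $\sigma|\zeta|$. Hence the map
\[
\mu:TS\to\mathfrak g,\qquad \langle\mu(X),\zeta\rangle=g_S(X,\zeta^*),
\]
has norm at most $1$.

For a constant $T$, let $U=\{(t,x)\in\R\times V\mid t>T+\rho(x)\}$. Let $A$ and $C$ be smooth functions of $(t,\rho)$, positive for $\rho>0$, with $A=\rho$ and $C=1$ near $\rho=0$. Then
\[
g_N=dt^2+d\rho^2+A^2g_S+C^2g_G
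\]
is a smooth metric on $N=U\times G$. The diagonal left action of $G$ on $N$ is free and isometric, and $(t,x,p)\mapsto(t,p^{-1}x)$ identifies $N/G$ with $U$. We denote the quotient metric by $g_U$.

Consider a point with $p=1$ and $\rho>0$, and write a tangent vector of $N$ as $(v,X,\xi)\in\R^2\oplus TS\oplus\mathfrak g$. It projects to $(v,X-\xi^*)$, and it is horizontal if and only if
\begin{equation}\label{horizontal}
\xi=-\kappa^2\mu(X),\qquad\text{where }\kappa=A/C.
\end{equation}
It follows that $g_U=dt^2+d\rho^2+g_{A,C}$, where $g_{A,C}$ is obtained from $A^2g_S$ by multiplying it by $(1+\kappa^2\sigma^2)^{-1}$ along the orbits.

More explicitly, the set $\{\sigma>0\}\subset S$ is the product of $\Sph^7$ with the open unit hemisphere $(\Sph^l_+,g_+)$. Here $\sigma$ is the height function of the hemisphere, which is a point if $l=0$. Split the round metric of $\Sph^7$ as $g_h+g_v$, horizontally and vertically for the Hopf fibration $\pi:\Sph^7\to\Sph^4$. Then
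\begin{equation}\label{link metric}
g_{A,C}=A^2g_++a^2g_h+c^2g_v,\qquad a=A\sigma,\quad c=\frac{aC}{\sqrt{a^2+C^2}}.
\end{equation}

\subsection{A criterion for nonnegative curvature}
Gradients and Hessians of $A$ and $C$ are always taken for the flat metric $dt^2+d\rho^2$. When $A$ and $C$ increase in the same direction, $g_N$ has negatively curved planes. The next proposition shows that the horizontal planes may avoid them.

\begin{proposition}\label{criterion}
Suppose that for $\rho>0$ we have
\begin{gather}
\Hess A\leq 0,\qquad \Hess A+\kappa^3\Hess C\leq 0,\label{cond1}\\
|\nabla C|\leq 1,\qquad |\nabla A|^2+2\kappa^3|\nabla A|\,|\nabla C|\leq 1.\label{cond2}
\end{gather}
Then $g_U$ has nonnegative sectional curvature.
\end{proposition}

\begin{proof}
By continuity and O'Neill's formula \cite{ONeill}, it is enough to consider horizontal planes of $N$ at points with $p=1$ and $\rho>0$. By the formulas for warped products \cite{BO}, the curvature operator of $g_N$ is block diagonal. It vanishes on $\Lambda^2\R^2$. It equals $-A^{-1}\Hess A$ on $\R^2\otimes TS$ and $-C^{-1}\Hess C$ on $\R^2\otimes\mathfrak g$. On $\Lambda^2TS$, $\Lambda^2\mathfrak g$ and $TS\otimes\mathfrak g$ it acts by the scalars
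\begin{equation}\label{scalars}
\frac{1-|\nabla A|^2}{A^2},\qquad\frac{1-|\nabla C|^2}{C^2},\qquad-\frac{\langle\nabla A,\nabla C\rangle}{AC}.
\end{equation}
Let $E=(v,X,\xi)$ and $F=(w,Y,\eta)$ be horizontal. Put $Z=v\otimes Y-w\otimes X$ and $Z'=v\otimes\eta-w\otimes\xi$. Using $g_S$ and $g_G$ for norms and contractions, we get
\begin{align*}
R_N(E,F,F,E)={}&-A\Hess A(Z,Z)-C\Hess C(Z',Z')\\
&+A^2(1-|\nabla A|^2)|X\wedge Y|^2-AC\langle\nabla A,\nabla C\rangle|X\otimes\eta-Y\otimes\xi|^2\\
&+C^2(1-|\nabla C|^2)|\xi\wedge\eta|^2.
\end{align*}
We show that each line is nonnegative. For the third, this follows from $|\nabla C|\leq 1$.

Let $(X_i)$ be an orthonormal eigenbasis of $\mu^*\mu$, with eigenvalues $m_i\in[0,1]$, and write $Z=\sum z_i\otimes X_i$. By \eqref{horizontal}, $Z'=-\kappa^2\sum z_i\otimes\mu(X_i)$. So the first line equals
\[
-A\sum_i\big(\Hess A+m_i\kappa^3\Hess C\big)(z_i,z_i),
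\]
which is nonnegative by \eqref{cond1}.

Again by \eqref{horizontal}, we have $X\otimes\eta-Y\otimes\xi=-\kappa^2(1\otimes\mu)(X\otimes Y-Y\otimes X)$. Its squared norm is at most $2\kappa^4|X\wedge Y|^2$. So the second line is at least
\[
A^2\big(1-|\nabla A|^2-2\kappa^3|\nabla A|\,|\nabla C|\big)|X\wedge Y|^2,
\]
which is nonnegative by \eqref{cond2}.
\end{proof}

We will also need the Hessian of a function $f(t,\rho)$ for the metric $g_U$. It is the restriction to horizontal vectors of the Hessian for $g_N$, and on $E=(v,X,\xi)$ the latter equals
\begin{equation}\label{hessian}
\Hess f(v,v)+A\langle\nabla A,\nabla f\rangle|X|^2+C\langle\nabla C,\nabla f\rangle|\xi|^2 .
\end{equation}

\section{Positively curved metrics on $\R^n$}\label{section metric}

\subsection{A class of concave functions}
We use the affine coordinates $u,\tau$ on the $(t,\rho)$-plane, and their ratio:
\[
u=1+\rho,\qquad \tau=t+\rho,\qquad s=\tau/u .
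\]
We assume $T\geq 2$, so that $\tau>T$ and $\tau\geq 2u$ on $U$.

\begin{definition}
A smooth positive function $F(u,\tau)$ on $\{u,\tau\geq 1\}$ is \emph{admissible} if it is concave, nondecreasing in each variable, and satisfies
\[
0<u\,\partial_uF+\tau\,\partial_\tau F\leq F,\qquad |\Hess F|\leq KF
\]
for some constant $K$.
\end{definition}

Since $|\nabla u|=1$ and $|\nabla\tau|=\sqrt2$, an admissible function satisfies
\begin{equation}\label{gradient}
|\nabla F|\leq F/u\qquad\text{on }U.
\end{equation}
The monomials $u^p\tau^{p'}$ with $p,p'\geq 0$ and $0<p+p'\leq 1$ are admissible, with a common constant $K$. Positive linear combinations of admissible functions are admissible.

Fix a smooth concave function $\psi$ with $\psi(x)=x$ for $x\leq\frac12$ and $\psi(x)=1$ for $x\geq\frac32$. For $x_1,x_2>0$, define a regularized minimum by
\[
x_1\sqcap x_2=x_2\,\psi(x_1/x_2).
\]
It is smooth, concave, homogeneous of degree one, and nondecreasing in each variable. Moreover,
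\begin{equation}\label{min}
\tfrac12\min(x_1,x_2)\leq x_1\sqcap x_2\leq\min(x_1,x_2),\qquad x_1\sqcap x_2=x_1\ \text{ if }x_2\geq 2x_1 .
\end{equation}

\begin{lemma}\label{admissible}
If $F_1$ and $F_2$ are admissible, then so is $F_1\sqcap F_2$, with a constant depending only on their constants.
\end{lemma}

\begin{proof}
Concavity and monotonicity are clear. Put $F=F_1\sqcap F_2$, and let $p_1,p_2\geq 0$ be the partial derivatives of $\sqcap$ at $(F_1,F_2)$. By homogeneity, $F=p_1F_1+p_2F_2$. Since $dF=p_1dF_1+p_2dF_2$, the first-order condition follows. Finally,
\[
\Hess F=p_1\Hess F_1+p_2\Hess F_2+F_2\,\psi''(F_1/F_2)\,d(F_1/F_2)^{\otimes2}.
\]
The forms $d\log F_i$ are bounded by an absolute constant, and $F_1$, $F_2$, $F$ are comparable wherever $\psi''\neq 0$. This gives the bound on $\Hess F$.
\end{proof}

\subsection{The warping functions}
Let $A_0(\rho)$ be a smooth concave function with $A_0=\rho$ near $0$ and $A_0=u/2$ for $\rho\geq 2$. Put $C_0=u-A_0$. Then $C_0=1$ near $0$ and $C_0=u/2$ for $\rho\geq 2$. Everywhere we have $\frac12\leq A_0'\leq 1$ and $A_0\leq C_0$.

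Next, set
\[
\lambda=\frac{17}{20},\qquad \varepsilon=\frac{1}{100(l+1)},\qquad e_i=\varepsilon^i\quad(i\geq 1),
\]
and define
\begin{equation}\label{hats}
\hat A=\sum_{i\geq 1}2^{-i}\,\tau^{\lambda-e_{2i}}\Big(\big(\tau^{e_{2i-1}}/s\big)^{3/4}\sqcap 1\Big),\qquad
\hat C=u^{1/2}\tau^{1/4}=\tau^{3/4}s^{-1/2}.
\end{equation}
By homogeneity, the $i$-th term of $\hat A$ is $2^{-i}\big(u^{3/4}\tau^{p_i}\sqcap\tau^{\lambda-e_{2i}}\big)$, where
\[
p_i=\tfrac1{10}+\tfrac34e_{2i-1}-e_{2i}\in\big[\tfrac1{10},\tfrac1{10}+\varepsilon\big].
\]
The exponents stay in a compact set, so the series converges locally uniformly with all derivatives. By Lemma \ref{admissible}, $\hat A$ is admissible, and so is $\hat C$. By \eqref{min},
\begin{equation}\label{rough}
\tfrac14\tau^{1/10}\leq\hat A\leq u^{3/4}\tau^{1/10+\varepsilon}.
\end{equation}

We now fix $T$ so large that $T^{3/100}\geq 16$, and define on $U$
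\[
A=A_0\sqcap\hat A,\qquad C=C_0\sqcap\hat C .
\]
Both $\hat A$ and $\hat C$ are at least $4$ on $U$, so $A=A_0$ and $C=C_0$ for $\rho\leq 3$. In particular $A$ and $C$ have the required form near $\rho=0$. For $\rho\geq 2$, they agree with the admissible functions $\frac u2\sqcap\hat A$ and $\frac u2\sqcap\hat C$, and are at least $\frac12$.

\begin{proposition}\label{nonnegative}
The sectional curvature of $g_U$ is nonnegative and bounded.
\end{proposition}

\begin{proof}
We check the hypotheses of Proposition \ref{criterion}. For $\rho\leq 3$ we have $\kappa\leq 1$, $C_0'=1-A_0'$ and $C_0''=-A_0''$. Then \eqref{cond1} is clear, and \eqref{cond2} follows from
\[
(A_0')^2+2A_0'(1-A_0')=1-(1-A_0')^2 .
\]

For $\rho\geq 2$, both $A$ and $C$ are concave, which gives \eqref{cond1}. By \eqref{gradient}, we have $|\nabla A|\leq A/u\leq\frac12$ and $|\nabla C|\leq C/u\leq\frac12$. Hence
\[
|\nabla A|^2+2\kappa^3|\nabla A|\,|\nabla C|\leq\frac14+2\Big(\frac{A^2}{Cu}\Big)^2,
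\]
and it suffices to show that $A^2/(Cu)\leq\frac12$. If $C=u/2$, this follows from $A\leq u/2$. Otherwise $\hat C<u$, so $C\geq\hat C/4$ by \eqref{min}. Then \eqref{rough} gives
\[
\frac{A^2}{Cu}\leq\frac{4\,u^{3/2}\tau^{1/5+2\varepsilon}}{u^{3/2}\tau^{1/4}}\leq 4\tau^{-3/100}\leq\frac12 .
\]
So the curvature is nonnegative.

The curvature of $g_N$ is bounded. For $\rho\leq 3$ this holds because the metric does not depend on $t$. For $\rho\geq 2$ it follows from admissibility and \eqref{scalars}. It remains to bound the O'Neill tensor $\mathcal A$. Let $Z_\zeta$ be the Killing field on $N$ generated by $\zeta\in\mathfrak g$. Then $|Z_\zeta|\geq C|\zeta|\geq|\zeta|/2$. Its dual $1$-form is $A^2\theta_S+C^2\theta_G$, where $\theta_S$ and $\theta_G$ are $1$-forms on $S$ and $G$ depending linearly on $\zeta$. Since $|\nabla A|,|\nabla C|\leq 1$, the differential of this form, and hence $\nabla Z_\zeta$, is bounded by a constant times $|\zeta|$. As $\langle\mathcal A_EF,Z_\zeta\rangle=-\langle\nabla_EZ_\zeta,F\rangle$ for horizontal $E,F$, the tensor $\mathcal A$ is bounded.
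\end{proof}

\subsection{A convex hypersurface}
The metric $g_U$ is incomplete and has flat planes. Passing to a hypersurface removes both defects. Let $m$ be an integer with
\begin{equation}\label{m}
m\geq 2+\lambda(l-1),
\end{equation}
and define $\nu\in(0,1]$ by $m\nu=2+\lambda(l-1)$. Put
\[
h(\rho)=2\sqrt{1+\rho^2},\qquad k(y)=(1+|y|^2)^{1/(2\nu)}\quad(y\in\R^{m+1}),
\]
and consider
\[
M=\big\{(t,x,y)\in U\times\R^{m+1}\ \big|\ t=T+h(\rho)+k(y)\big\}.
\]
This is a graph over all of $V\times\R^{m+1}$, so $M$ is diffeomorphic to $\R^n$ with $n=l+m+9$. Let $g$ be the metric induced on $M$ by $g_U+|dy|^2$.

\begin{proposition}\label{positive}
The metric $g$ is complete, and its sectional curvature is positive and bounded.
\end{proposition}

\begin{proof}
The function $\rho+|y|$ is proper and Lipschitz on $M$, so $g$ is complete.

Let $f=h(\rho)-t$. We claim that its Hessian for $g_U$ is nonnegative, with kernel $\R\partial_t$. Near $\rho=0$, the metric $g_N$ is the product of a Euclidean metric with $g_G$, and $h$ has positive definite Hessian on $V$. A horizontal vector with no component along $V$ is a multiple of $\partial_t$, so the claim holds there.

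For $\rho>0$ we use \eqref{hessian}. In view of $h''>0$ and \eqref{horizontal}, it suffices to show that
\[
\langle\nabla A,\nabla f\rangle>0,\qquad\langle\nabla C,\nabla f\rangle\geq 0 .
\]
For $\rho\leq 3$ these quantities are $A_0'h'$ and $C_0'h'$, which have the required signs. For $\rho\geq 2$ we have $h'>1$, so every admissible $F$ satisfies
\[
\langle\nabla F,\nabla f\rangle=h'\,\partial_uF+(h'-1)\,\partial_\tau F>0 .
\]
This proves the claim. Formula \eqref{hessian} also shows that the Hessian of $f$ is bounded.

Since $\nu\leq 1$, the Hessian of $k$ is positive definite. It is bounded by a constant times $1+|\nabla k|$. Now $M$ is a level set of $f+k$, and $\partial_t$ is nowhere tangent to $M$. Also $|\nabla(f+k)|^2\geq 1+|\nabla k|^2$. Therefore the second fundamental form of $M$ is definite and bounded. We conclude by the Gauss equation and Proposition \ref{nonnegative}.
\end{proof}

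\section{The asymptotic behavior}\label{section asymptotic}

In this section we fix an integer $j\geq 2$ and a sufficiently large number $\tau_j$. The constants implicit in $\lesssim$ and $\asymp$ may depend on $j$, $l$ and $m$. In the $(u,\tau)$-plane, consider
\[
R_j=\{\tau\geq\tau_j,\ \tau^{e_{2j}}\leq s\leq 2\tau^{e_{2j-2}}\},\qquad L_i=\{\tau^{e_i}\leq s\leq 2\tau^{e_i}\}.
\]
For $\tau\geq\tau_j$, the layers $L_{2j}$, $L_{2j-1}$, $L_{2j-2}$ are disjoint and lie in $R_j$. The even layers border $R_j$, and the odd layer lies between them.

On $R_j$ we have $\frac12\tau^{1-e_2}\leq u\leq\tau^{1-e_{2j}}$. The equation of $M$ reads $k(y)=\tau-\rho-h(\rho)-T$, so it determines $|y|$ as a function on $R_j$. This function satisfies $|y|\asymp\tau^\nu$. It has bounded gradient, because $|\nabla k|$ is bounded below for $|y|\geq 1$. So the part of $M$ over $R_j$ is $R_j\times S\times\Sph^m$, and there
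\begin{equation}\label{model}
g\asymp d\tau^2+du^2+g_{A,C}+\tau^{2\nu}g_{\Sph^m}.
\end{equation}

\subsection{The oscillation of the warping functions}
The norms of our forms will be governed by the weight
\[
W=A^{l+4}C^{-3}.
\]
It is large on the odd layers and small on the even ones.

\begin{lemma}\label{oscillation}
On $R_j$ we have $4C\leq A$ and
\begin{align}
A^{l-1}&\lesssim\tau^{m\nu-2}s^{3/4},\label{est everywhere}\\
W&\lesssim\tau^{m\nu}s^{-13/10}&&\text{on }L_{2j}\cup L_{2j-2},\label{est even}\\
W&\gtrsim\tau^{m\nu}s^{7/5}&&\text{on }L_{2j-1}.\label{est odd}
\end{align}
\end{lemma}

\begin{proof}
On $R_j$ we have $\hat A,\hat C\leq\tau^\lambda\leq u/2$, so $A\asymp\hat A$ and $C\asymp\tau^{3/4}s^{-1/2}$. Since $s\geq\tau^{e_{2j+1}}$ and $\frac34e_{2j+1}\geq e_{2j+2}$, the term $i=j+1$ of \eqref{hats} gives the lower bound in
\[
\tau^\lambda s^{-3/4}\lesssim A\leq\tau^\lambda .
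\]
As $l-1\geq-1$ and $\lambda(l-1)=m\nu-2$, this implies \eqref{est everywhere}. It also gives $C/A\lesssim\tau^{-1/10}s^{1/4}$, so $4C\leq A$ when $\tau_j$ is large.

Next, $5\lambda-\frac94=2$, so $\lambda(l+4)-\frac94=m\nu$. Hence
\begin{equation}\label{W}
W\asymp\tau^{m\nu}\,(A/\tau^\lambda)^{l+4}\,s^{3/2}.
\end{equation}
Consider an even layer $L_{2p}$, where $p\in\{j-1,j\}$ and $s\asymp\tau^{e_{2p}}$. The terms of \eqref{hats} with $i\leq p$ add up to at most $\tau^{\lambda-e_{2p}}\asymp\tau^\lambda s^{-1}$. Those with $i>p$ add up to at most
\[
\tau^\lambda\big(\tau^{e_{2p+1}}/s\big)^{3/4}\asymp\tau^\lambda s^{-\frac34(1-\varepsilon)}.
\]
So $A\lesssim\tau^\lambda s^{-7/10}$, and \eqref{est even} follows from \eqref{W}.

On $L_{2j-1}$, the term $i=j$ gives $A\gtrsim\tau^{\lambda-e_{2j}}\asymp\tau^\lambda s^{-\varepsilon}$. Since $(l+4)\varepsilon\leq\frac1{25}$, we get \eqref{est odd} from \eqref{W}.
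\end{proof}

\subsection{Two forms on the deformed sphere}
Let $\omega_4$ be a volume form of total mass $1$ on $\Sph^4$, and choose a $3$-form $\Theta$ on $\Sph^7$ with $d\Theta=\pi^*\omega_4$. The Hopf fibration has Hopf invariant $\pm1$ (see \cite[\S17]{BT} for the integral formula), so
\begin{equation}\label{Hopf}
\int_{\Sph^7}\Theta\wedge d\Theta=\pm1 .
\end{equation}
Let $b_0$ be an $l$-form of integral $1$ on $\Sph^l_+$, supported in $\{\sigma\geq\frac12\}$; for $l=0$ take $b_0=1$. Fix a smooth function $\chi:\R\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. On $R_j\times S$ define
\[
\gamma=\chi(A\sigma/C)\,\Theta,\qquad b=d\Theta\wedge b_0 .
\]
Both forms vanish near $\sigma=0$, so they are smooth. The form $b$ is closed, of degree $l+4$. Since $4C\leq A$, we have $\gamma=\Theta$ on the support of $b$.

\begin{lemma}\label{sphere}
Measure norms with $d\tau^2+du^2+g_{A,C}$, and integrate over $S$ with the volume form of $g_{A,C}$. Then at each point of $R_j$,
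\[
\int_S|\gamma|^2\lesssim W,\qquad\int_S|d\gamma|^2\lesssim A^{l-1},\qquad\int_S|b|^2\lesssim W^{-1}.
\]
Here $d$ is the exterior derivative on $R_j\times S$.
\end{lemma}

\begin{proof}
We use the notation of \eqref{link metric}. All three forms are supported in $\{a\geq C\}$. There $c\asymp C$ and $c\leq a$, and the volume form of $g_{A,C}$ is comparable to $A^la^4C^3$ times that of $\Sph^l_+\times\Sph^7$. Moreover $|\Theta|\lesssim C^{-3}$, while $|d\Theta|\lesssim a^{-4}$ because $d\Theta$ is horizontal. The first estimate follows. So does the third, since $|b|\lesssim A^{-l-4}$.

For the second, write
\[
d\gamma=\chi(a/C)\,d\Theta+\chi'(a/C)\,d(a/C)\wedge\Theta .
\]
We have $|dC|\lesssim 1$ and $|da|\leq|dA|+A|d\sigma|\lesssim 1$. The last term is supported in $\{C\leq a\leq 2C\}$, where its norm is $\lesssim C^{-4}\asymp a^{-4}$. Hence $|d\gamma|\lesssim a^{-4}$, and
\[
\int_S|d\gamma|^2\lesssim A^{l-4}C^3\int_{\Sph^l_+\cap\{\sigma\geq C/A\}}\sigma^{-4}\lesssim A^{l-4}C^3\,(A/C)^3=A^{l-1}.
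\]
For $l\geq 1$ we used that $\sigma$ is the sine of the distance to the equator. For $l=0$ the last integral equals $1$.
\end{proof}

\section{$L^2$ harmonic forms}\label{section forms}

We detect harmonic forms by the following standard consequence of the Hodge decomposition.

\begin{lemma}\label{duality}
Let $(M,g)$ be a complete oriented Riemannian manifold of dimension $n$. Let $\alpha_1,\dots,\alpha_r$ and $\beta_1,\dots,\beta_r$ be smooth closed $L^2$ forms of degrees $n-q$ and $q$ respectively. If the matrix $\big(\int_M\alpha_i\wedge\beta_j\big)$ is invertible, then $\dim\cH^q(M,g)\geq r$.
\end{lemma}

\begin{proof}
The space $\cH^q$ is isomorphic to the quotient of the closed $L^2$ $q$-forms by the $L^2$ closure of the forms $d\varphi$, with $\varphi$ smooth and compactly supported \cite[Section 1]{Carron}. The functionals $\beta\mapsto\int_M\alpha_i\wedge\beta$ are continuous on $L^2$, and vanish on each $d\varphi$ by Stokes' theorem. So they descend to the quotient, where they show that the classes of the $\beta_j$ are independent.
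\end{proof}

\subsection{Two families of closed forms}
We return to the manifold $M$ of Section \ref{section metric}, and put $q=l+5$, so that $n-q=m+4$. Let $\omega$ be a volume form of total mass $1$ on $\Sph^m$, and let
\[
\chi_i=\chi(s\,\tau^{-e_i}).
\]
The form $d\chi_i$ is supported in $L_i$ and satisfies $|d\chi_i|\lesssim 1/u$. For fixed $\tau$, the layer $L_i$ is an interval of the form $[u_0,2u_0]$.

For $j\geq 2$, define
\[
\eta_j=\chi(\tau/\tau_j)\,(\chi_{2j}-\chi_{2j-2})\,\gamma\wedge\omega,\qquad\alpha_j=d\eta_j .
\]
The form $\eta_j$ is supported over $R_j$, and extends by zero to a smooth form on $M$. So $\alpha_j$ is a closed $(n-q)$-form on $M$.

The closed $q$-form $d\chi_{2j-1}\wedge b$ extends by zero to $M\cap\{\tau>\tau_j\}$. On $M\cong V\times\R^{m+1}$, the function $\tau=T+\rho+h+k$ is proper and strictly increasing along rays from the origin. So $M\cap\{\tau>\tau_j\}$ is homotopy equivalent to $\Sph^{n-1}$. Since $0<q<n-1$, our form has a primitive there. Cutting off this primitive and differentiating, we obtain a smooth closed $q$-form $\beta_j$ on $M$ such that
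\[
\beta_j=d\chi_{2j-1}\wedge b\qquad\text{outside a compact set.}
\]

\begin{proposition}\label{L2}
The forms $\alpha_j$ and $\beta_j$ are square integrable.
\end{proposition}

\begin{proof}
We may discard a compact set and use the metric \eqref{model}. Integration over $\Sph^m$ contributes a factor $\tau^{-m\nu}$ for $\alpha_j$, and a factor $\tau^{m\nu}$ for $\beta_j$. Recall that $1/u=s/\tau$.

By Lemma \ref{sphere}, the integral of $|\alpha_j|^2$ over a large level set of $\tau$ is at most a constant times
\[
\tau^{-m\nu}\Big(\int_{R_j}A^{l-1}\,du+\int_{L_{2j}\cup L_{2j-2}}\frac{W}{u^2}\,du\Big),
\]
where the integrals are taken at fixed $\tau$. By \eqref{est everywhere}, the first term contributes at most a constant times
\[
\tau^{-2}\int_0^{\tau^{1-e_{2j}}}(\tau/u)^{3/4}\,du=4\,\tau^{-1-e_{2j}/4}.
\]
By \eqref{est even}, the second contributes $\lesssim\tau^{-1}\sup s^{-3/10}\leq\tau^{-1-3e_{2j}/10}$. Both are integrable in $\tau$ at infinity.

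For $\beta_j$, Lemma \ref{sphere} and \eqref{est odd} bound the integral over a large level set by a constant times
\[
\tau^{m\nu}\int_{L_{2j-1}}\frac{du}{u^2\,W}\lesssim\tau^{-1-2e_{2j-1}/5},
\]
which is integrable as well.
\end{proof}

\begin{proposition}\label{pairing}
For $i,j\geq 2$ we have $\int_M\alpha_i\wedge\beta_j=\pm\delta_{ij}$.
\end{proposition}

\begin{proof}
By Proposition \ref{L2}, the integral is the limit of the integrals over the compact sets $\{\tau\leq R\}$. The function $\tau$ is smooth and has no critical point near the support of $\eta_i$. For large $R$, Stokes' theorem gives
\[
\int_{\{\tau\leq R\}}\alpha_i\wedge\beta_j=\int_{\{\tau=R\}}(\chi_{2i}-\chi_{2i-2})\,\gamma\wedge\omega\wedge d\chi_{2j-1}\wedge b .
\]
Fix $p\neq 2j-1$. On $L_{2j-1}\cap\{\tau=R\}$ with $R$ large, the function $\chi_p$ equals $1$ if $p>2j-1$, and $0$ if $p<2j-1$. So $\chi_{2i}-\chi_{2i-2}=\delta_{ij}$ there, and the integral vanishes for $i\neq j$. For $i=j$ we may replace $\gamma$ by $\Theta$. Up to sign, the integral is then
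\[
\int d\chi_{2j-1}\cdot\int_{\Sph^m}\omega\cdot\int_{\Sph^l_+}b_0\cdot\int_{\Sph^7}\Theta\wedge d\Theta,
\]
which equals $\pm1$ by \eqref{Hopf}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
The Hodge star identifies $\cH^q$ with $\cH^{n-q}$, so we may assume $q\leq n/2$. Put $l=q-5$ and $m=n-q-4$. Then $l\geq 0$, $m\geq l+1$ and $n=l+m+9$. If $l\geq 1$, then $2+\lambda(l-1)\leq l+1\leq m$. If $l=0$, then $m=n-9\geq 2$. In both cases \eqref{m} holds.

Proposition \ref{positive} provides a complete metric $g$ of bounded positive sectional curvature on $M\cong\R^n$. By Propositions \ref{L2} and \ref{pairing}, Lemma \ref{duality} applies to any finite number of the pairs $(\alpha_j,\beta_j)$. Hence $\cH^q(M,g)$ is infinite-dimensional.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bounded forms}]
A complete noncompact manifold with $0<\sec\leq\Lambda$ has injectivity radius at least $\pi/\sqrt\Lambda$; see \cite[Appendix B]{CK}. So the unit balls of $(M,g)$ have volume bounded below. Let $\alpha\in\cH^q(M,g)$. Since the curvature is bounded, the Weitzenb\"ock formula gives $\operatorname{div}\nabla|\alpha|^2\geq-K|\alpha|^2$ for some constant $K$. The mean value inequality on unit balls then bounds $|\alpha|$ by a constant times $\|\alpha\|_{L^2}$. So all elements of the infinite-dimensional space $\cH^q(M,g)$ are bounded.
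\end{proof}

\subsection{Some examples in low degrees}
In the middle degree, an ordinary Cheeger deformation already produces one harmonic form.

\begin{example}\label{low}
Let $q=2$ or $q=4$. The metric $d\rho^2+\frac14(\rho+\tanh\rho)^2g_{\Sph^{2q-1}}$ on $\R^{2q}$ has positive sectional curvature. Multiply it by the group $\Sph^{q-1}$, and divide by the diagonal action, where the group acts on $\R^{2q}$ by the Hopf action. Horizontal planes project injectively to $T\R^{2q}$, so the quotient metric on $\R^{2q}$ is again complete and positively curved. At infinity the Hopf fibres have size comparable to $1$, and the base $\Sph^q$ has size comparable to $\rho$.

Let $\Theta$ be a primitive on $\Sph^{2q-1}$ of the pullback of a volume form of mass $1$ on $\Sph^q$, and put $\alpha=d(\chi(\rho)\Theta)$. Then $\alpha$ is square integrable, because $\int_1^\infty\rho^{-q}d\rho<\infty$. Moreover $\int\alpha\wedge\alpha=\pm1$ is the Hopf invariant. By Lemma \ref{duality}, $\cH^q\neq 0$. For $q=2$ the metric is bi-Lipschitz to the Taub-NUT metric, whose $L^2$ harmonic $2$-form is well known; see Hausel, Hunsicker and Mazzeo \cite{HHM}, who compute the $L^2$ cohomology of fibred ends of this kind.
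\end{example}

\end{document}
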